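\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\newcommand{\nd}{\nabla_{\mathrm d}}
\newcommand{\nr}{\nabla_{\mathrm r}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\para}[1]{\vspace{3mm}\noindent\textbf{#1.}}

\title[Rigidity of smooth metrics among H\"older metrics]
{The anisotropic Calder\'on problem: rigidity of smooth metrics among H\"older metrics}
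\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth compact Riemannian manifold of dimension at least three is determined by its Dirichlet-to-Neumann map on an arbitrary boundary patch among all manifolds with $C^{0,9/10}$ metrics, and in particular among all Lipschitz metrics. No smallness, convexity or topological condition is imposed. The competing metric may violate unique continuation, and the statement is false if both metrics are only H\"older continuous. The proof combines a Carleman estimate on a product of negatively curved manifolds with a quadratic estimate for the low frequencies of the difference of the metrics. Each estimate enlarges the frequency range in which the other is available.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n\ge3$, and let $\Gamma\subset\p M$ be open and nonempty. For $\phi\in C_c^\infty(\Gamma)$, let $u_\phi$ be the harmonic function with boundary value $\phi$. The local Dirichlet-to-Neumann (DN) map is defined by
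\[
\la\Lambda_{g,\Gamma}\phi,\phi'\ra=\int_M\la du_\phi,du_{\phi'}\ra_g\,dV_g .
\]
The anisotropic Calder\'on problem, which originates in \cite{Cal}, asks whether this map determines $(M,g)$ up to an isometry fixing $\Gamma$.

For a long time the answer was known only under structural assumptions. These included smooth isotropic conductivities \cite{SU}, real analytic metrics \cite{LeU,LaU}, and certain conformal classes with a product structure \cite{DKSU}. Lin \cite{Lin} and Mu\~noz-Thon and Stefanov \cite{MS} proved that the Euclidean metric is rigid among smooth metrics close to it in a norm with more than $n/2+1$ derivatives; \cite{MS} also covers conformally Euclidean backgrounds. The problem for two arbitrary smooth metrics was then solved in \cite{OAI}. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} simplified that proof and extended it to magnetic Schr\"odinger operators.

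The picture is different at low regularity. Unique continuation fails for metrics in $C^{0,\alpha}$, for every $\alpha<1$ \cite{Plis,Miller}. Daud\'e, Kamran and Nicoleau \cite{DKN} used this to construct nonisometric metrics, H\"older continuous of any order $\alpha<1$, with the same local DN map. For bounded measurable scalar conductivities, even the full DN map is insufficient \cite{OAI2}. It is therefore natural to ask whether a rough medium can imitate a smooth one. The proofs in \cite{OAI,CFKU} do not decide this. They continue a mixed Green kernel exactly, which uses unique continuation for both metrics and control of several derivatives of their difference.

\para{Main results} We show that such an imitation is impossible, even with less than one derivative.

\begin{theorem}[Rigidity of smooth metrics]\label{thm:main}
Let $M$ and $M'$ be smooth compact connected manifolds with boundary, of dimension $n\ge3$. Let $\Gamma$ be a nonempty open subset of $\p M$, smoothly identified with an open subset of $\p M'$. Let $g$ be a smooth Riemannian metric on $M$, and let $g'$ be a Riemannian metric of class $C^{0,9/10}$ on $M'$. If
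\[
\Lambda_{g,\Gamma}=\Lambda_{g',\Gamma},
\]
then there is a homeomorphism $\Psi:M\to M'$ with $\Psi|_\Gamma=\Id$ which restricts to a $C^{1,9/10}$ diffeomorphism of the interiors and satisfies $g=\Psi^*g'$.
\end{theorem}

The theorem contains the uniqueness result of \cite{OAI}, which is not used in the proof. It shows that smoothness can be detected at the boundary: a $C^{0,9/10}$ metric that is not isometric to a smooth one differs in its DN map, on every patch, from every smooth metric. By \cite{DKN}, the smoothness of $g$ cannot be weakened to $C^{0,\alpha}$ for any $\alpha<1$. We have not optimized the exponent $9/10$, and we do not treat two Lipschitz metrics. The Euclidean case reads as follows.

\begin{corollary}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded connected domain. Every $C^{0,9/10}$ metric on $\overline\Omega$ with the Euclidean DN map on some open part of $\p\Omega$ is isometric to the Euclidean metric.
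\end{corollary}

\para{Reduction to a conductivity theorem} We prove Theorem~\ref{thm:main} by enlarging a small ball on which the manifolds are known to agree. An inversion built from the Green functions gives harmonic coordinates in which this ball becomes the exterior of the unit ball. The distant parts of the manifolds shrink to a small hole near the origin, and we represent them by small nonlocal operators.

Write $B_R=\{|x|<R\}$, $\la x\ra=(1+|x|^2)^{1/2}$ and $H:\p^2=H^{ij}\p_i\p_j$. Fix a smooth cutoff $\theta$ that vanishes on $B_{1/8}$ and equals $1$ outside $B_{1/6}$. Consider the real operators
\[
\cL_1=\diver(D\nabla)+\cK_1,\qquad \cL_2=\diver(D\nabla)+\theta H:\p^2+\cK_2
\]
under the following hypotheses.
\begin{itemize}
\item[(H1)] $D$ is a smooth symmetric matrix field on $\R^n$, $\diver D=0$ outside $B_{1/9}$, and $|\p^a(D-I)|\le\varepsilon\la x\ra^{-|a|}$ for $|a|\le k_*$.
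\item[(H2)] $H$ is symmetric and supported in $\overline{B_1}$, $\diver H=0$ outside $B_{1/9}$, and $\|H\|_{C^{0,9/10}}\le\varepsilon$. The $\cK_j$ are operators on $L^2(B_{1/2})$ of norm at most $\varepsilon$, extended by zero.
\item[(H3)] For every solution of $\cL_1u=0$ in $B_4$ there is a solution of $\cL_2Tu=0$ in $B_4$ with $Tu=u$ outside $B_1$.
\item[(H4)] For each $P$ in a fixed basis of the harmonic polynomials of degree at most $k_*$, there is a solution of $\cL_1u_P=0$ in $\R^n$ with $|\p^a(u_P-P)|\le\varepsilon\la x\ra^{k_*}$ for $|x|\ge1/2$ and $|a|\le k_*$. The basis contains $1,x^1,\dots,x^n$, and for these $u_P=Tu_P=P$ outside $B_{1/2}$.
\end{itemize}
We write $\cV$ for the span of the $u_P$.

\begin{theorem}[Rigidity in a shell]\label{thm:cond}
There are $k_*$ and $\varepsilon>0$, depending only on $n\ge3$, such that \textup{(H1)--(H4)} imply $H(y)=0$ for $|y|^2>0.85$.
\end{theorem}

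\para{Outline of the proof} We regard $u\mapsto Tu(y)$ as a functional on solutions, and want to show that it is the evaluation at $y$. We alternate between two statements. First, if the frequencies of $H$ below $z^{1-\eta}$ are small, then the functional is concentrated within distance $1/z$ of $y$, up to a polynomial loss. Here $\eta=10^{-3}$. Second, such concentration forces the frequencies of $H$ below $z^{1-\eta/10}$ to be quadratically small. The second range is larger than the first, so the argument can be iterated. The frequency $z$ has to depend on the point, since it must stay bounded near the hole and tend to infinity in the shell.

The first statement is the main difficulty. The convexity of our weight gains only a factor $z^{-1}$, while the rough term has relative size $z^{-9/10}$. However, the rough term oscillates, and we prove a much stronger estimate for functions that oscillate along the diagonal of the product. This allows the rough term to be absorbed at second order.

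Several ideas are borrowed. Harmonic coordinates combined with a quadratic estimate on a finite frequency range come from \cite{Lin}; see also \cite{MS}. The functional $u\mapsto Tu(y)$, the exterior cap and the form of the radius function are from \cite{OAI}. The use of a negatively curved conformal metric, and of the difference of the two Laplacians, is from \cite{CFKU}. Our basic identity is modeled on H\"ormander's $L^2$ method \cite{Hor} and on Berndtsson's use of it for families of Bergman spaces \cite{Ber}.

\para{Organization of the paper} Section~\ref{sec:weight} constructs the weight, and Section~\ref{sec:carleman} proves the Carleman estimate. Section~\ref{sec:moments} contains the quadratic estimate and the proof of Theorem~\ref{thm:cond}. Section~\ref{sec:metric} proves Theorem~\ref{thm:main}.

\section{Negatively curved metrics and the weight}\label{sec:weight}

In Sections~\ref{sec:weight}--\ref{sec:moments} we assume (H1)--(H4) and put $g=(\det D)^{1/(n-2)}D^{-1}$. Fix an even $\psi_0\in C_c^\infty(B_1)$ of integral one, and let $S_\rho$ be convolution with $\rho^{-n}\psi_0(\cdot/\rho)$.

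\para{The conformal metrics} For $0.8\le a\le1.5$ and $0<s\le1/10$, set
\begin{equation}\label{eq:f}
f(y)=\log z_0+|y|^2-\frac2\eta\log\Big(s\log\big(1+e^{(a-|y|^2)/s}\big)\Big),
\end{equation}
and let $z=e^f$, $r=1/z$, $b=z^\eta$ and $h=z^2g$. Implicit constants are independent of $a$, $s$ and $z_0$ unless stated otherwise. We write $o(1)$ for a quantity that can be made arbitrarily small, uniformly in $a$ and $s$, by taking first $z_0$ large and then $\varepsilon$ small.

The function $\omega_s(t)=s\log(1+e^{t/s})$ is increasing and log-concave, and $|(\log\omega_s)^{(k)}|\lesssim\omega_s^{-k}$. Hence $z\gtrsim z_0$ everywhere, $z\lesssim z_0$ on $B_{3/4}$, and
\[
|\p^kf|\lesssim b^k\quad(1\le k\le8),\qquad \p^2f\ge\max\{2,|\p f|/|y|\}\,I .
\]
The sectional curvature of $h$ on a $g$-orthonormal pair $e_1,e_2$ is
\[
r^2\Big(K_g-\sum_i\Hess_gf(e_i,e_i)-|df|_g^2+\sum_idf(e_i)^2\Big)\le-r^2 .
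\]
Thus $(\R^n,h)$ is a Cartan--Hadamard manifold, with $|\nabla^k\mathrm{Rm}|\lesssim(br)^{k+2}$ for the orders used below. The function $z$ varies by a bounded factor on $h$-balls of radius comparable to $c/(br)=cz^{1-\eta}$.

Until the end of Section~\ref{sec:carleman}, covariant derivatives, norms and integrals refer to $h$, or to $h\oplus h$ on the product. The indices $1$ and $2$ refer to the variables $x$ and $y$, so $z_1=z(x)$ and $z_2=z(y)$. Let $\ell=d_h(x,y)$, and let $\Pi$ be parallel transport from $y$ to $x$. Note that $z_1\lesssim z_2(1+\ell)^2$. Put
\[
\Box=\Delta_1-\Delta_2,\qquad \ell_j=\min\{\la\ell\ra,z_j^{9/10}\},\qquad w_j=r_j^2\ell_j .
\]

For $\ell\le4z_2^{9/10}$ we rescale $h$ by $(br)^2$ and use the expansions of normal coordinates. The covariant derivatives of $\ell^2$ of order $k=2,3,4$ then differ from their Euclidean values by $O((br)^2\ell^{4-k})$, and $|\nabla\Pi|\lesssim(br)^2\ell$. The quadratic Ricci terms of $\Delta_1\ell^2$ and $\Delta_2\ell^2$ agree, so
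\begin{equation}\label{eq:box}
|\nabla^k\Box\ell^2|\lesssim(br)^3\ell^{3-k},\qquad k\le2 .
\end{equation}

\para{The weight} Let $m$ be a large constant depending only on $n$, fixed in Lemma~\ref{lem:inner} before $z_0$ is chosen. Define the even function $F$ by
\[
F(0)=F'(0)=0,\qquad F''(\ell)=m^{-1}(1+\ell^2/m^2)^{-3/4}.
\]
Then $2<F'(\infty)<3$. We call $\{\ell\le3z_2^{3/4}\}$ the \emph{inner region} and $\{\ell\ge z_2^{3/4}\}$ the \emph{outer region}. In the outer region $\ell_j\gtrsim z_j^{3/4}$, and therefore
\begin{equation}\label{eq:wlow}
w_j\gtrsim\ell_j^{-5/3},\qquad w_j\gtrsim r_j^{5/4}.
\end{equation}

\begin{lemma}\label{lem:weight}
There is a smooth function $\Phi(x,y)$, with bounded derivatives of orders one to four, such that $2\ell-C\le\Phi\le3\ell+C$ and $\Phi=F(\ell)$ for $\ell\le z_2^{9/10}$. In the outer region, $|\nabla_j\Phi|\asymp1$ and
\begin{gather*}
\Hess\Phi(v,v)\ge\sum_jw_j\big(c|v_j^\perp|^2-o(1)|v_j|^2\big),\\
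|\nabla_j^2\Phi|\lesssim\ell_j^{-1},\qquad |\nabla_j^3\Phi|+|\nabla_j^4\Phi|=o(w_j),
\end{gather*}
where $v_j^\perp$ is the component orthogonal to $\nabla_j\Phi$. There the mixed derivatives of orders two to four are $O(\ell^{-1})$, and those of orders three and four are $o(\sqrt{w_1w_2})$.
\end{lemma}

\begin{proof}
The second variation formula gives $\Hess\ell(v,v)\ge\int(|J'|^2+r^2|J|^2)$, where $J$ is the normal Jacobi field with end values $v_j^\perp$. Use this on the whole geodesic and on a segment of length $\min\{\ell,z_j^{9/10}\}$ at each end. We obtain
\begin{equation}\label{eq:hess}
\Hess\ell(v,v)\gtrsim\ell^{-1}|v_1^\perp-\Pi v_2^\perp|^2+\sum_jr_j^2\min\{\ell,z_j^{9/10}\}|v_j^\perp|^2 .
\end{equation}
Testing the index form with a linear field on such a segment gives $|\nabla_j^2\ell|\lesssim\ell_j^{-1}$ for $\ell\ge1$. Convexity of $|J|$ gives $|\nabla_1\nabla_2\ell|\le\ell^{-1}$. For $1\le\ell\le4z_2^{9/10}$, the derivatives of $F(\ell)$ of order $k$ are $O(\ell^{1-k})$. By \eqref{eq:wlow}, $F(\ell)$ has all the stated properties in this range.

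For $\ell\ge z_2^{9/10}$ we have $\ell\gtrsim z_j^{9/10}$ and $w_j\asymp z_j^{-11/10}$ for both $j$. Here let $\Phi'$ be the average, against $\psi_0(s_1)\psi_0(s_2)$, of $F(\ell)$ composed with
\[
(x,y)\mapsto\big(x+r_1^{1/2}s_1,\ y+r_2^{1/2}s_2\big).
\]
The $j$th factor of this map moves points by $O(z_j^{1/2})$, is an isometry up to a factor $1+o(1)$, and has covariant Hessian $O(b_j^2z_j^{-3/2})=o(w_j)$. The direction of $\nabla_j\ell$ changes by $o(1)$. Thus the bounds on the first and second derivatives pass to $\Phi'$.

Each further derivative in the $j$th variable can be put on the mollifier, and gains $z_j^{-1/2}$. Hence the pure derivatives of orders three and four are $O(z_j^{-7/5})$. The mixed ones are $O((\max_j z_j)^{-9/10}(\min_j z_j)^{-1/2})$. Both bounds are sufficient.

Finally, join $F(\ell)$ to $\Phi'$ by a cutoff in $z_2^{9/10}\le\ell\le2z_2^{9/10}$. The derivatives of order $k$ of their difference are $O(z_2^{1/2}\ell^{-k})$ there, which is $o(w_j)$ for $k\ge2$.
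\end{proof}

\section{A Carleman estimate on the product}\label{sec:carleman}

Set $P_j=z^{-(n+2)/2}(\det g)^{-1/2}\cL_jz^{(n-2)/2}$. Then
\[
P_1=\Delta+V+\cK_1',\qquad P_2=\Delta+V+B+\cK_2',
\]
where $V=O(b^2r^2)$, the $\cK_j'$ act on $L^2(B_{1/2})$ with norm $O_{z_0}(\varepsilon)$, and $B$ comes from $\theta H:\p^2$. Since $\diver H=0$, the transpose of $\theta H:\p^2$ is $H:\p^2(\theta\,\cdot)$. So both $B$ and $B^*$ are second order operators in nondivergence form. Their coefficients are entries of $H$ multiplied by smooth functions that vary on the Euclidean scale $1/b$.

Let $P_1$ act in $x$ and $P_2$ in $y$, and define
\[
Q_j=e^\Phi\Delta_je^{-\Phi},\qquad \wt Q_1=e^\Phi P_1^*e^{-\Phi},\qquad \wt Q_2=e^\Phi P_2e^{-\Phi}.
\]
For a pair $v=(\kappa,\varphi)$ of real functions on the product, put
\[
\cD v=(Q_2\kappa-Q_1\varphi,\ Q_1^*\kappa+Q_2^*\varphi),
\]
and define $\wt\cD$ in the same way with $\wt Q_j$. The principal part of $\cD$ is $\Delta_2+i\Delta_1$ acting on $\kappa+i\varphi$, so both systems are elliptic. We write $|v|_k=\sum_{i\le k}|\nabla^iv|$. Local elliptic estimates will be summed over unit balls, on which all our weight functions are essentially constant.

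\begin{proposition}\label{prop:carleman}
Put $\rho=r^{1-\eta}$, and suppose that
\begin{equation}\label{eq:tol}
|S_{\rho(y)}H(y)|\le\rho(y)^{3/2}\qquad\text{for all }y .
\end{equation}
Then every $v\in H^2$ satisfies $\int(w_2\kappa^2+w_1\varphi^2)\lesssim\|\wt\cD v\|^2$.
\end{proposition}

We assume \eqref{eq:tol} in this section. Together with the H\"older bound, it gives
\begin{equation}\label{eq:delta}
|H|\le r^{0.899}.
\end{equation}
By density, it suffices to consider smooth compactly supported $v$.

\subsection{Integral identities}

Put $\sigma_1=\varphi$ and $\sigma_2=-\kappa$. Expanding the squares gives
\begin{equation}\label{eq:id}
\|\cD v\|^2=\sum_{j,k}\|Q_j^*\sigma_k\|^2+I,\qquad I=\sum_{j,k}\la[Q_j^*,Q_k]\sigma_k,\sigma_j\ra .
\end{equation}
With $Z=(Z_1,Z_2)$ and $Z_j=\nabla_j\sigma_j-\sigma_j\nabla_j\Phi$, we have
\begin{equation}\label{eq:levi}
\begin{aligned}
I=\int\Big(&8\Hess\Phi(Z,Z)+8\sum_j\sigma_j\la\nabla\Delta_j\Phi,Z\ra-8\sum_j\sigma_j^2\Ric(\nabla_j\Phi,\nabla_j\Phi)\\
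&+\sum_{j,k}\sigma_j\sigma_k\big(2\Delta_j\Delta_k\Phi-8|\nabla_j\nabla_k\Phi|^2\big)\Big).
\end{aligned}
\end{equation}
Indeed, $Q_j^*-Q_j=2A_j$ with $A_j=2\nabla_j\Phi\cdot\nabla_j+\Delta_j\Phi$. The $j$th diagonal term of $I$ is the usual Carleman commutator
\[
\int\Big(8\nabla_j^2\Phi(\nabla_j\sigma_j,\nabla_j\sigma_j)+8\nabla_j^2\Phi(\nabla_j\Phi,\nabla_j\Phi)\sigma_j^2-2(\Delta_j^2\Phi)\sigma_j^2\Big),
\]
and Bochner's formula puts it in the stated form. Since $Q_1$ and $Q_2$ commute, the two mixed terms add up to $4\la[A_1,Q_2]\sigma_2,\sigma_1\ra$. Moving all $x$-derivatives onto $\sigma_1$ gives the remaining terms of \eqref{eq:levi}.

We also need two estimates in one variable. Let $p>0$ be a bounded weight and $\Theta=|\nabla_j^2\Phi|+|\nabla_j\log p|$. Multiply $Q_j^*u$ by $p\nabla_j\Phi\cdot\nabla_ju$ and by $pu$, and integrate by parts. This gives
\begin{align}
\int p\,(\nabla_j\Phi\cdot\nabla_ju)^2&\lesssim\int p\,|Q_j^*u|^2+\int p\,\Theta\,(u^2+|\nabla_ju|^2),\label{eq:rad1}\\
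\Big|\int p\,\big(|\nabla_ju|^2-|\nabla_j\Phi|^2u^2\big)\Big|&\lesssim\int p\,|Q_j^*u||u|+\int p\,\Theta\,(u^2+|\nabla_ju|^2).\label{eq:rad2}
\end{align}
Thus, where $\Theta$ is small and $|\nabla_j\Phi|\asymp1$, the tangential gradient $\nabla_j^\perp u$ and $Q_j^*u$ control both $u$ and $\nabla_ju$.

\subsection{The inner region}

Here $z_1\asymp z_2$. We write $z=z_2$, $r=r_2$, $w=r^2\la\ell\ra$ and
\[
\mathcal N(v)^2=\int w|v|_2^2,\qquad \nd=\nabla_1+\Pi\nabla_2,\qquad \nr=\tfrac12(\nabla_1-\Pi\nabla_2).
\]
The derivative $\nd$ is the derivative along the diagonal. The next lemma controls it with a much larger weight than $w$.

\begin{lemma}\label{lem:inner}
If $v$ is supported in the inner region, then
\[
\mathcal N(v)+\|\la\ell\ra^{-3/4}\nd v\|\lesssim\|\cD v\|.
\]
\end{lemma}

\begin{proof}
Write $\sigma_1=\nu+u$ and $\sigma_2=\nu-u$. Let $q^2$ be the sum of squares in \eqref{eq:id}, and let $Q=Q_1-Q_2$. Then $q^2\ge\|Q^*u\|^2$. Since $Q_1^*+Q_2^*$ is elliptic, weighted norms of $|u|_2$ and $|\nu|_2$ are bounded by $q$ and the same weighted norms of $u$ and $\nu$. Put
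\[
\omega=\nabla_1\ell,\qquad \mu=F'/\ell,\qquad Y=F'\omega\cdot\nd,\qquad \gamma=\mu^2+F''F'^2 .
\]
Split $I=I_0+I_1$, where $I_0$ is the part quadratic in $u$.

\emph{The term $I_0$.} Because $|\nabla_1\Phi|=|\nabla_2\Phi|$, we have $Q^*=\Box+\mathcal A$ and $Q=\Box-\mathcal A$, where $\mathcal A=2Y+\Box\Phi$. With $u'=(\nabla_1u,-\nabla_2u)$, integration by parts gives
\[
I_0=\|Qu\|^2-\|Q^*u\|^2=-4\la\Box u,\mathcal Au\ra=\int\big(8\Hess\Phi(u',u')-2(\Box^2\Phi)u^2\big).
\]
By \eqref{eq:box}, $|\Box^2\Phi|+|\Box\Phi|^2=o(w)$. Now use \eqref{eq:hess}, the inequality $\mu\ge F''$, and the identity $\|\Box u\|^2+\|\mathcal Au\|^2=\|Q^*u\|^2+I_0/2$. We obtain
\begin{gather}
I_0\ge c\int\big(F''|\nd u|^2+r^2F'\ell\,|\nabla_1^\perp u|^2\big)-o(\mathcal N^2),\label{eq:I0}\\
\|Yu\|^2\le q^2+I_0+o(\mathcal N^2).\label{eq:Y}
\end{gather}

\emph{The term $I_1$.} We first compute for a flat metric. Then $\Phi$ is a function of $x-y$, with Hessian $\Sigma=\mu I+(F''-\mu)\,\omega\otimes\omega$ and Laplacian $\vartheta=\operatorname{tr}\Sigma$. Moreover,
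\[
Z_1-Z_2=\nd u+2(\nr-F'\omega)\nu,\qquad Q^*=2(\nr+F'\omega)\cdot\nd .
\]
Insert this in \eqref{eq:levi}, and integrate the term $32\mu\,\nd u\cdot(\nr-F'\omega)\nu$ by parts. The result is
\begin{align*}
I_1=\int\Big(&32\Sigma(\nr\nu,\nr\nu)+32F''F'^2\nu^2-16\mu\,\nu\,Q^*u-8(\Delta\vartheta)\nu^2\\
&+32\frac{F''-\mu}{F'}\,Yu\,(\omega\cdot\nr\nu-F'\nu)+\frac{16\vartheta'-32\mu'}{F'}\,\nu\,Yu\Big).
\end{align*}
Let $\mathcal E=\int F''(|\omega\cdot\nr\nu|^2+F'^2\nu^2)$. The first two terms are at least $32\mathcal E$, and
\[
\mathcal E\ge-2\int F''F'\nu\,\omega\cdot\nr\nu=\int\big((F''F')'+(n-1)F''\mu\big)\nu^2 .
\]
For $\ell\le m^{3/4}$ the last coefficient is $(n+O(m^{-1/2}))\mu^2$. For $\ell\ge m^{3/4}$ it is $O(\mu^2)$, while $F''F'^2\gtrsim m^{1/2}\mu^2$. As $n\ge3$, it follows that $31\mathcal E\ge80\int\mu^2\nu^2$ for large $m$. On the other hand,
\[
16\mu|\nu Q^*u|\le\tfrac56|Q^*u|^2+77\mu^2\nu^2 .
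\]
The remaining coefficients satisfy, uniformly in $m$,
\[
|\Delta\vartheta|\lesssim\mu^3,\quad |F''-\mu|\lesssim\mu F',\quad |\vartheta'|+|\mu'|\lesssim\mu^2F',\quad \mu+\mu^2/F''\lesssim1/m .
\]
The Cauchy--Schwarz inequality therefore gives
\[
I_1\ge c\int\gamma\nu^2-\tfrac56q^2-Cm^{-1}\|Yu\|^2 .
\]
We now fix $m$ so large that \eqref{eq:Y} absorbs the last term. Then $\gamma\gtrsim\la\ell\ra^{-3/2}\gtrsim w$.

For the metric $h$, the expansions in Section~\ref{sec:weight} show that this computation changes by
\[
O\Big(\int(br)^2\la\ell\ra\,|\nu|_1\big(|u|_1+|\nu|_1\big)\Big).
\]
Since $\ell\lesssim z^{3/4}$, we have $(br)^2\la\ell\ra=o(\sqrt{\gamma w})$. Consequently,
\begin{equation}\label{eq:inner1}
q^2+\int\Big(\la\ell\ra^{-3/2}\big(|\nd u|^2+|\nu|_2^2\big)+r^2F'\ell\,|\nabla_1^\perp u|^2\Big)\lesssim\|\cD v\|^2+o(\mathcal N^2).
\end{equation}

\emph{Control of $u$.} Apply \eqref{eq:rad1} and \eqref{eq:rad2} with $p=w$ and $j=1$. Here $\Theta\lesssim\la\ell\ra^{-1}+br$. For a sufficiently large constant $R$, we conclude that $\int wu^2$ is bounded by the left side of \eqref{eq:inner1} plus $C\int_{\ell\le R}r^2u^2$.

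Consider the vector field $V_0=r^2\la y\ra^{-1}y\cdot\p_y$. Its length is $O(r)$, and
\[
\diver_hV_0=r^2\Big(\diver\frac y{\la y\ra}+(n-2)\frac{y\cdot\p f}{\la y\ra}+O(\varepsilon)\Big)\ge cr^2 .
\]
The field $(\Pi V_0,V_0)$ annihilates $\ell$, and its divergence is at least $cr^2/2$ for $\ell\le2R$. Integrating its derivative of $\chi(\ell)^2u^2$ by parts gives
\[
\int_{\ell\le R}r^2u^2\lesssim\int_{\ell\le2R}|\nd u|^2 .
\]
Thus $\mathcal N^2$ is bounded by the left side of \eqref{eq:inner1}, and the lemma follows.
\end{proof}

The rough term cannot be absorbed directly, because $r^{0.899}$ is much larger than $w^{1/2}$ for small $\ell$. We first remove the part of $v$ that oscillates along the diagonal.

\begin{lemma}\label{lem:rough}
If $v$ is supported in $\{\ell\le2z^{3/4}\}$, then $\mathcal N(v)\lesssim\|\wt\cD v\|$.
\end{lemma}

\begin{proof}
Let $\mathcal N=\mathcal N(v)$, and let $e$ denote any quantity bounded by $C\|\wt\cD v\|+o(\mathcal N)$. The contributions of $V$ and $\cK_j'$ are $o(\mathcal N)$. Hence $\|\cD v+\mathcal Bv\|\le e$, where $\mathcal B$ collects the conjugates of $B$ and $B^*$. By \eqref{eq:delta}, $\|r^{0.11}\cD v\|\le e$. Applying Lemma~\ref{lem:inner} to $r^{0.11}v$ gives
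\begin{equation}\label{eq:strong}
\|r^{0.11}\la\ell\ra^{-3/4}\nd v\|\le e .
\end{equation}

For $|s|\le1$, let $\tau_s(x,y)=(x+\rho(y)s,\,y+\rho(y)s)$. This map moves points by $O(z^\eta)$. The coefficients of $\cD$, and the smooth factors in those of $\mathcal B$, vary on the Euclidean scale $1/b$ under diagonal translations. Therefore
\begin{equation}\label{eq:comm}
\cD(v\circ\tau_s)-(\cD v)\circ\tau_s=(R_sv)\circ\tau_s+O\big((b\rho)^2|v|_2\circ\tau_s\big),
\end{equation}
where $R_s$ is a second order operator, linear in $s$, whose coefficients are $O(b\rho)=O(r^{1-2\eta})$ and vary on the same scale.

The Euclidean diagonal derivative differs from $\nd$ by $O(br\ell)\nabla$. So for $\ell\lesssim z^{1/2}$, the difference $v\circ\tau_s-v$ is bounded by an average of $z^\eta(|\nd v|+br\ell|\nabla v|)$. In this range,
\[
r^{1/2}z^\eta\lesssim r^{0.11}\la\ell\ra^{-3/4},\qquad r^{1/2}z^\eta br\ell=o(w^{1/2}).
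\]
Thus \eqref{eq:strong} bounds the $L^2$ norm of $r^{1/2}(v\circ\tau_s-v)$ there by $e$. Ellipticity and \eqref{eq:comm} improve this to
\begin{equation}\label{eq:diff}
\big\|r^{1/2}|v\circ\tau_s-v|_2\big\|_{L^2(\ell\le3z^{1/2})}\le e .
\end{equation}

Let $Sv=\int\psi_0(s)\,v\circ\tau_s\,ds$. Take a cutoff $\chi$ equal to $1$ for $\ell\le z^{1/2}$ and to $0$ for $\ell\ge2z^{1/2}$, and put $v_1=v-\chi(v-Sv)$. Then
\[
\cD v_1=(1-\chi)\cD v+\chi S\cD v+\chi[\cD,S]v-[\cD,\chi](v-Sv).
\]
We claim that each term has norm at most $e$.

For the first term, $|H|=o(w^{1/2})$ when $\ell\ge z^{1/2}$. For the second, write $\mathcal Bv$ as a sum of terms $H\cdot v'$, where $v'$ is a smooth factor times a derivative of $v$. Then
\[
S(H\cdot v')=(S_\rho H)\cdot v'+O(r^{0.899})\int|\psi_0(s)|\,|v'\circ\tau_s-v'|\,ds .
\]
The first summand is controlled by \eqref{eq:tol}. The second is controlled by \eqref{eq:diff}, up to an error $O(r^{0.899}b\rho|v|_2)$.

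For the third term, integrate \eqref{eq:comm} in $s$. Since $\psi_0$ is even, $\int\psi_0(s)R_sv\,ds=0$. What remains is $O(b\rho)$ times the differences in \eqref{eq:diff}, plus $O((b\rho)^2|v|_2)$. The fourth term has coefficients $O(r^{1/2})$, so \eqref{eq:diff} applies to it as well.

Lemma~\ref{lem:inner} now gives $\mathcal N(v_1)\le e$. Since $w^{1/2}\lesssim r^{3/4}$ on the support of $\chi$, \eqref{eq:diff} gives $\mathcal N(v-v_1)\le e$. Hence $\mathcal N\le e$.
\end{proof}

\subsection{The outer region}

\begin{lemma}\label{lem:outer}
If $v$ is supported in the outer region, then $\sum_j\int w_j\sigma_j^2\lesssim\|\wt\cD v\|^2$.
\end{lemma}

\begin{proof}
Now let $q^2=\sum_j\|Q_j^*\sigma_j\|^2$ and $\mathcal N^2=\sum_j\int w_j\sum_{i\le2}|\nabla_j^i\sigma_j|^2$. Put $E_j=\wt Q_j-Q_j$. Expand $\|\wt\cD v\|^2$ and discard $\|\wt Q_1^*\kappa\|^2+\|\wt Q_2^*\varphi\|^2$. This gives
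\[
\|\wt\cD v\|^2\ge q^2+I+2\sum_j\la Q_j\sigma_j,E_j\sigma_j\ra+2\la\mathcal C\sigma_2,\sigma_1\ra,
\]
where $\mathcal C=[\wt Q_1^*,\wt Q_2]-[Q_1^*,Q_2]$. Lemma~\ref{lem:weight}, \eqref{eq:wlow} and \eqref{eq:levi} yield
\[
I\ge c\sum_j\int w_j|\nabla_j^\perp\sigma_j|^2-o(\mathcal N^2).
\]
By \eqref{eq:rad1}, \eqref{eq:rad2} and ellipticity in each variable, $q^2+I\gtrsim q^2+\mathcal N^2$. It remains to show that the other terms are $o(q^2+\mathcal N^2)$.

Consider $\la Q_j\sigma_j,E_j\sigma_j\ra$. The part due to $V$ is negligible by \eqref{eq:wlow}. The part due to $\cK_j'$ is negligible because $w_j\ge c(z_0)$ when the $j$th variable lies in $B_{1/2}$. For the part due to $B$, write $Q_2=Q_2^*-2A_2$. Only the term containing $\nabla_2\Phi\cdot\nabla_2\sigma_2$ needs an argument. It is bounded by a multiple of
\[
\int r_2^{0.52}(\nabla_2\Phi\cdot\nabla_2\sigma_2)^2+\int r_2^{1.278}\sum_{i\le2}|\nabla_2^i\sigma_2|^2 .
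\]
We apply \eqref{eq:rad1} with $p=r_2^{0.52}$. Since $p\Theta\lesssim r_2^{1.27}=o(w_2)$, both integrals are negligible.

Finally, consider $\mathcal C$. Operators in different variables commute if they are conjugated by the same exponential. So the part of $E_2$ due to $B$ contributes $2[A_1,E_2]$. Its coefficients are $H$ times mixed derivatives of $\Phi$. After moving the $x$-derivative onto $\sigma_1$, we have a form in $\sigma_j$ and $\nabla_j\sigma_j$ with coefficients $O(r_2^{0.899}\ell^{-1})=o(\sqrt{w_1w_2})$.

In the same way, the part due to $\cK_1'$ is a commutator with a first order operator in $y$. Its size is $O_{z_0}(\varepsilon)$ times the oscillation of $\nabla_2\Phi$ and $\nabla_2^2\Phi$ over $x\in B_{1/2}$. This oscillation is $O_{z_0}(w_2^{1/2})$ by Lemma~\ref{lem:weight} and \eqref{eq:wlow}. The part due to $\cK_2'$ is symmetric, and $V$ does not contribute.
\end{proof}

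\begin{proof}[Proof of Proposition~\ref{prop:carleman}]
Take $\chi=1$ for $\ell\le z_2^{3/4}$ and $\chi=0$ for $\ell\ge2z_2^{3/4}$. Apply Lemma~\ref{lem:rough} to $\chi v$ and Lemma~\ref{lem:outer} to $(1-\chi)v$. The local part of $[\wt\cD,\chi]$ has first order, with coefficients $O(z_2^{-3/4})=o(w_j^{1/2})$ supported where $w_1\asymp w_2$. It is absorbed using ellipticity. The nonlocal part acts on $L^2(B_{3/4}\times B_{3/4})$ with norm $O_{z_0}(\varepsilon)$, and is absorbed too.
\end{proof}

\subsection{Concentration of the transfer operator}

For a solution of $\cL_1u=0$ in $\R^n$, define
\[
\|u\|_{f,y,\lambda}^2=\int_{\R^n}|u(x)|^2e^{-2\lambda d_h(x,y)}\,dx .
\]

\begin{proposition}\label{prop:transfer}
There is $N_1=N_1(n)$ with the following property. Assume \eqref{eq:tol}. Let $0.8\le t_1\le4$, and let $\bar z$ be the value of $z$ on $\{|y|^2=t_1\}$. Suppose that, for all solutions $u$,
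\begin{equation}\label{eq:cut}
|Tu(y)|\le\bar z^{\,n}\|u\|_{f,y,3}\qquad\text{when }t_1\le|y|^2\le t_1+\bar z^{-\eta}.
\end{equation}
Then $|\p^aTu(y)|\le\bar z^{N_1}\|u\|_{f,y,1}$ for $|a|\le2$ and $0.8\le|y|^2\le t_1$.
\end{proposition}

\begin{proof}
Let $\wt T=z^{-(n-2)/2}Tz^{(n-2)/2}$, which maps solutions of $P_1$ to solutions of $P_2$. Precompose $\wt T$ with the Poisson extension for $P_1$, averaged over spheres of radii between $4$ and $5$. This represents $\wt T$ on $B_3$ by a square integrable kernel $k_0(x,y)$, compactly supported in $x$, with $P_2k_0=0$.

Let $\chi(y)$ be a cutoff that passes from $1$ to $0$ in the middle third of the shell in \eqref{eq:cut}. Then $k=\chi k_0$ satisfies $P_2k=F_0:=[P_2,\chi]k_0$. By \eqref{eq:cut} and interior estimates, $F_0(\cdot,y)$ has norm at most $\bar z^C$ as a functional on $\{\wt u\in e^{\Phi(\cdot,y)}L^2:P_1\wt u=0\}$. By duality there is $k_1\in C_c^\infty$ with $\|e^\Phi(F_0-P_1^*k_1)\|\le\bar z^C$. The pair $(\kappa,\varphi)=e^\Phi(k,k_1)$ lies in $L^2$, and
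\[
\wt Q_2\kappa-\wt Q_1\varphi=F_1,\qquad \|F_1\|\le\bar z^C .
\]

Project this pair onto the orthogonal complement of $\{(\wt Q_1\xi,\wt Q_2\xi):\xi\in C_c^\infty\}$, and call the result $v=(\kappa',\varphi')$. Since $\wt Q_1$ and $\wt Q_2$ commute, $\wt\cD v=(F_1,0)$ in distributions. The kernel $e^{-\Phi}\kappa'$ still represents $\chi\wt T$ on solutions.

For large $\lambda$, both $\wt\cD-\lambda$ and its adjoint are isomorphisms from $H^2$ to $L^2$. Indeed, they are small perturbations of $\Delta_2\pm i\Delta_1-\lambda$. Hence $v\in H^2$, and Proposition~\ref{prop:carleman} gives $\|r_2\kappa'\|\lesssim\bar z^C$.

Fix $y_0$ with $0.8\le|y_0|^2\le t_1$. Since $\Phi\ge2\ell-C$ and $z_1\lesssim z_2(1+\ell)^2$, the $L^2$ norm of $Tu$ on the unit $h$-ball about $y_0$ is at most $\bar z^C\|u\|_{f,y_0,1}$. Schauder estimates for $(D+H):\p^2Tu=0$ finish the proof.
\end{proof}

\section{Moment estimates and proof of the conductivity theorem}\label{sec:moments}

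In this section norms and derivatives are Euclidean, and $A=D+H$. We fix
\[
N=8N_1,\qquad K=\lceil20(N+3)/\eta\rceil+N+1 .
\]
We take $k_*$ large compared with $K$.

\subsection{The moments of \texorpdfstring{$T$}{T}}

For $|y|\ge1/2$, solutions of $\cL_1u=0$ satisfy $D:\p^2u=0$. All their derivatives are therefore linear combinations of the \emph{reduced} derivatives $\p^au$ with $a_n\le1$. A derivative of order $k\ge2$ involves only reduced derivatives of orders $2,\dots,k$. Terms of order less than $k$ contain a derivative of $D$.

By (H4), for $1/2\le|y|\le3$ we can choose $u^{y,a}\in\cV$, smooth in $y$, whose reduced $K$-jets at $y$ form the dual basis. For $|a|\le1$ we choose the affine functions. Define
\[
T_a(y)=(Tu^{y,a})(y),\qquad T_k(y)=\sum_{|a|=k}T_a(y)\zeta^a .
\]
We regard $T_k$ as a homogeneous polynomial in $\zeta$ modulo $D\zeta\cdot\zeta$. Then $T_0=1$ and $T_1=0$, and $T_k=0$ outside $B_1$ for $k\ge2$.

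We say that $\{|y|^2\ge t\}$ is \emph{$\rho$-resolved} if, on this set and for all $\rho'\in[\rho,1]$,
\[
|T_k|\le(\rho')^{k+2/3}\quad(2\le k\le K),\qquad |S_{\rho'}H|\le(\rho')^{3/2}.
\]

\begin{lemma}[Quadratic estimate]\label{lem:moments}
Let $0.8\le t\le3/2$. Suppose that
\begin{equation}\label{eq:tail}
|\p^aTu(y)|\lesssim Z^{N-i}\|u\|_\cV,\qquad |a|\le2,\quad t\le|y|^2\le4,
\end{equation}
whenever $u\in\cV$ vanishes to order $i\in\{K-1,K,K+1\}$ at $y$. There are constants $\rho_0,C>0$ such that, if $\{|y|^2\ge t\}$ is $\rho$-resolved and $Z^{-1+\eta/20}\le\rho\le\rho_0$, then $\{|y|^2\ge t+C\rho\}$ is $\rho/2$-resolved.
\end{lemma}

\begin{proof}
Replace $\rho$ by any number in $[\rho/2,\rho]$, which changes the hypotheses only by constants. Put $\tau_k=\rho^{-k}T_k$, $\tau=(\tau_2,\dots,\tau_K)$, $\tau_{K+1}=0$ and $\p'=\rho\p$. We have $|\tau|\lesssim\rho^{2/3}$, and $|H|\lesssim\rho^{0.9}$ by the H\"older bound. Fix a large $p$, and let $\|\cdot\|_*$ be the supremum of $L^p$ averages over balls of radius $\rho$. Each step below shrinks the region by $O(\rho)$.

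\emph{Step 1: the system.} For $u\in\cV$, the function $u-\sum_a\p^au(y)u^{y,a}$ vanishes to order $K+1$ at $y$. Its $j$th derivative in the parameter $y$ vanishes to order $K+1-j$. Thus \eqref{eq:tail} and $A:\p^2Tu=0$ give
\[
A:\p^2\Big(\sum_aT_a\p^au\Big)=O(Z^{N+1-K}).
\]
The reduced $(K+2)$-jet of $u$ is arbitrary. Comparing coefficients and using the choice of $K$, we obtain for $2\le k\le K+1$, modulo $D\zeta\cdot\zeta$,
\begin{equation}\label{eq:sys}
\begin{aligned}
A:\p'^2\tau_k+2(A\zeta\cdot\p')\tau_{k-1}&+(H\zeta\cdot\zeta)\tau_{k-2}+\rho c_k\tau_{k-1}\\
&=O\big(\rho|\p'\tau|+\rho^{1.9}|\tau|+\rho^3\big).
\end{aligned}
\end{equation}
Here the $c_k$ are smooth matrices, $O(\varepsilon)$ together with their derivatives. Local $W^{2,p}$ estimates give $|\p'\tau|+\|\p'^2\tau\|_*\lesssim\rho^{2/3}$.

\emph{Step 2: low frequencies.} We use the following theorem of Smith \cite{Smith}. Let $\mathcal X$ be a homogeneous first order system with constant coefficients whose symbol is injective at every nonzero complex frequency. Then its kernel consists of polynomials, and $\|w\|_{W^{1,p}}\lesssim\|\mathcal Xw\|_{L^p}+\|w\|_{L^p}$ on bounded Lipschitz domains.

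The theorem applies to $\mathcal X=2\zeta\cdot\p$ on each degree of $\mathbb C[\zeta]/(\zeta\cdot\zeta)$, because this ring is an integral domain for $n\ge3$. On our shells, for functions that vanish near the outer sphere, the term $\|w\|_{L^p}$ can be removed by compactness. The estimate persists for the small perturbation $\mathcal X_k=2D\zeta\cdot\p+c_k$.

Let $S$ be convolution at scale $\rho$ with any function in a bounded subset of $C_c^\infty(\R^n)$. For $k\ge3$, \eqref{eq:sys} gives
\[
\rho\mathcal X_kS\tau_{k-1}=-D:\p'^2S\tau_k+f_k .
\]
The term $f_k$ consists of the mollified products of $H$ with $\tau$, $\p'\tau$ and $\p'^2\tau$, the mollified right side of \eqref{eq:sys}, and commutators. The commutators are $O(\rho\|\p'\tau\|_*+\rho\|\p'^2\tau\|_*+\rho^2\|\tau\|_*)$. Hence $|\p'^jf_k|\lesssim e$ for each fixed $j$, with $e=\rho^{0.9+2/3}$.

Apply Smith's estimate to $\p'^jS\tau_{k-1}$, descending from $k=K+1$. This bounds $\rho\|S\tau\|_{W^{1,p}}$ and $\|\p'^jS\tau\|_{L^p}$, $j\ge1$, by $Ce$. Sobolev embedding yields
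\begin{equation}\label{eq:low}
|S\tau|\lesssim e/\rho,\qquad |\p'^jS\tau|\lesssim e\rho^{-n/p}\quad(j\ge1).
\end{equation}

\emph{Step 3: the bound for $H$.} The equation with $k=2$ now gives $SH=\lambda D+H'$, where $\lambda$ is a scalar function vanishing near the outer sphere and $|\p'^jH'|\lesssim e\rho^{-n/p}$. Taking the divergence gives $D\nabla\lambda=-\diver H'$. Ne\v cas's inequality $\|\lambda\|_{L^p}\lesssim\|\nabla\lambda\|_{W^{-1,p}}$ \cite{Nec} and Sobolev embedding at scale $\rho$ show that $|\lambda|\lesssim e\rho^{-2n/p}$. For large $p$,
\begin{equation}\label{eq:SH}
|SH|\lesssim\rho^{1.56}.
\end{equation}

\emph{Step 4: derivatives of $\tau$.} Fix $y$, and choose a mollifier $\psi$ that is radial for the metric $D(y)^{-1}$. Then $\delta_0-\psi=D(y):\p^2\psi_1$, where $\psi_1$ has compact support and $|\nabla\psi_1(s)|\lesssim|s|^{1-n}$. Thus
\[
|\p'\tau_k(y)|\lesssim|\p'S\tau_k(y)|+\|D(y):\p'^2\tau_k\|_*,
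\]
where the last norm is taken near $y$. By \eqref{eq:sys} and \eqref{eq:low}, the right side is $O(\rho^{0.9}+\sup|\p'\tau_{k-1}|)$. Ascending from $k=2$, we get $|\p'\tau|\lesssim\rho^{0.9}$. The $W^{2,p}$ estimate for $\tau-\tau(y)$ then gives $\|\p'^2\tau\|_*\lesssim\rho^{0.9}$.

\emph{Step 5: a second descent.} By \eqref{eq:SH} and Step 4,
\[
S(H\tau)=(SH)\tau+O(\rho^{1.8})=O(\rho^{1.8}).
\]
The other terms of $f_k$ are now $O(\rho^{1.8})$ as well. So \eqref{eq:low} holds with $e=\rho^{1.8}$, and
\[
|\tau|\le|S_\rho\tau|+O(\rho^{0.9})\lesssim\rho^{0.8}.
\]
For small $\rho_0$, this and \eqref{eq:SH} are the required bounds.
\end{proof}

\subsection{Proof of the conductivity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Fix $z_0$ as required in Section~\ref{sec:carleman}. Next choose a large $\lambda_0$, and set
\[
\lambda_j=\lambda_0(1+\eta/4)^j,\qquad d_j=\lambda_j^{-1/4},\qquad a_0=0.8,\qquad a_{j+1}=a_j+d_j .
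\]
We require $\sum d_j\le0.05$. The number $\varepsilon$ is chosen last. Put $E_j(t)=\lambda_j(t-a_j)^2$.

For $a_j+d_j/2\le t\le3/2$, let $f_{j,t}$ be the function \eqref{eq:f} with $a=(a_j+t)/2$ and $s=1/(\eta\lambda_j(t-a_j))$. As a function of $t'=|y|^2$, it follows the tangent line of $E_j$ at $t$:
\begin{equation}\label{eq:line}
l(t')\le f_{j,t}(t')\le l(t')_++t'+O(\log\lambda_j),\qquad l(t')=\lambda_j(t-a_j)(2t'-t-a_j).
\end{equation}
The error is negligible, since $E_j(t)\ge\lambda_j^{1/2}/4$. For $t'<a$ we also have $f_{j,t}(t')\le O(1)+(2/\eta)\log(1/(a-t'))$. In these bounds the constants may depend on $z_0$.

We prove two statements by induction on $j$.
\begin{itemize}
\item[$(\mathrm P_j)$] If $t=|y|^2\in[a_j+d_j/2,3/2]$ and $f=f_{j,t}$, then $|\p^aTu(y)|\le e^{Nf(y)}\|u\|_{f,y,1}$ for $|a|\le2$ and all solutions $u$.
\item[$(\mathrm R_j)$] If $t\in[a_{j+1},3/2]$, then $\{|y|^2\ge t\}$ is $e^{-(1-\eta/10)E_j(t)}$-resolved.
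\end{itemize}
Elliptic estimates show that $T-\Id=O(\varepsilon)$ as a map from solutions in $L^2(B_4)$ to $C^2(B_3\setminus B_{1/2})$. Stage zero involves only a bounded range of scales, so it holds for small $\varepsilon$. Suppose that the statements hold through stage $j$. Fix $f=f_{j+1,t}$, and write $t=a_{j+1}+x_0$.

\emph{Verification of \eqref{eq:tol}.} If $t'=|y|^2\in[a_{j+1},3/2]$, then \eqref{eq:line} gives $(1-\eta)f(t')\le(1-\eta/10)E_j(t')$, and $(\mathrm R_j)$ applies. If $t'\in[a_{i+1},a_{i+2}]$ with $i<j$, then the parameter $a$ of $f$ satisfies $a-t'\ge d_{i+2}/4$. Hence $f(t')=O(\log\lambda_i)$, and $(\mathrm R_i)$ applies. For $t'\le a_1$, $f$ is bounded in terms of $\lambda_0$, and the smallness of $\varepsilon$ suffices. For $t'>3/2$ the left side of \eqref{eq:tol} vanishes.

\emph{Verification of \eqref{eq:cut}.} Take $t_1=a_{j+1}+4x_0$, and let $y$ lie in the shell in \eqref{eq:cut}. If $|y|>1$, then $Tu(y)=u(y)$, and interior estimates suffice. Otherwise put $f'=f_{j,|y|^2}$. By \eqref{eq:line}, $f(y)$ is approximately $7\lambda_{j+1}x_0^2$, while $f'(y)\ge16\lambda_jx_0^2$. The slope of $f'$ is almost four times that of $f$, or more. Thus $f'\ge2f$ on $\{|x|\ge|y|\}$. Write $z=e^{f(y)}$ and $Z=e^{f'(y)}\ge z^2$.

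Let $\|u\|_{f,y,3}\le1$. Then $|\p^au(y)|\lesssim z^{n/2+|a|}$. Set $u^K=\sum_a\p^au(y)u^{y,a}$. By $(\mathrm R_j)$, $|T_k(y)|\le z^{-k}$, and therefore $|Tu^K(y)|\lesssim z^{n/2}$. For $|x-y|\le c/z$,
\[
|(u-u^K)(x)|\lesssim z^{n/2}(z|x-y|)^{K+1}.
\]

Let $d$ and $d'$ be the distances associated with $f$ and $f'$. For $|x-y|\le Z^{-2\eta}$ we have $d'\asymp Z|x-y|$ and $d\lesssim z|x-y|$. For other $x$,
\[
d'\gtrsim\max\{e^{f'(x)},Z\}^{1-2\eta},\qquad d\lesssim e^{f(x)}+z,
\]
where the second bound uses a path through the origin. Hence $d'\ge3d+cZ^{1/3}$ whenever $|x-y|\ge c/z$. It follows that
\[
\|u-u^K\|_{f',y,1}\lesssim z^{n/2}(z/Z)^{K+1}.
\]
Now $(\mathrm P_j)$ and $K\ge2N$ give $|T(u-u^K)(y)|\lesssim z^{n/2}$. This proves \eqref{eq:cut} when $\lambda_0$ is large.

\emph{Conclusion of the step.} By \eqref{eq:line}, $f(t_1)\le8f(t)$. So Proposition~\ref{prop:transfer} gives $(\mathrm P_{j+1})$.

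Let $t\in[a_{j+2},3/2]$ and $t'=t-\lambda_j^{-2}$. If $u\in\cV$ vanishes to order $i$ at $y$, then $\|u\|_{f,y,1}\lesssim e^{-if(y)}\|u\|_\cV$ for every function $f$ of the form \eqref{eq:f}. Hence $(\mathrm P_{j+1})$ implies \eqref{eq:tail} on $\{|y|^2\ge t'\}$, with $Z=e^{E_{j+1}(t')}$. Start from $(\mathrm R_j)$ at $t'$, and apply Lemma~\ref{lem:moments} repeatedly. The total loss in the radius is $O(e^{-\lambda_j^{1/2}/2})$, which is less than $t-t'$. We reach the scale $Z^{-1+\eta/20}$, which is smaller than $e^{-(1-\eta/10)E_{j+1}(t)}$. This proves $(\mathrm R_{j+1})$.

If $0.85<|y|^2\le3/2$, then $E_j(|y|^2)\to\infty$. Thus $|S_\rho H(y)|\le\rho^{3/2}$ for all $0<\rho\le1$, and $H(y)=0$.
\end{proof}

\section{Metric rigidity in dimensions \texorpdfstring{$n\ge3$}{n>=3}}\label{sec:metric}

We return to the notation of Theorem~\ref{thm:main}, and put $\alpha=9/10$. Unique continuation will be used only for equations with smooth coefficients.

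\subsection{Exterior extension}

Test the DN map with $\chi(x)e^{i\lambda x\cdot\xi}$ in a boundary chart and let $\lambda\to\infty$. Freezing the coefficients, which requires only their continuity, determines $(\det\gamma)^{1/2}|\xi|_\gamma$, where $\gamma$ is the induced boundary metric. Since $n\ge3$, the two induced metrics agree on $\Gamma$.

Use boundary normal coordinates $(x,s)$ on $M$. On $M'$, let $\nu'$ be the inward unit normal, and use the $C^{1,\alpha}$ coordinates $(x,s)\mapsto(x,0)+s(S_s\nu')(x)$. In both systems the metric equals $ds^2+\gamma$ at $s=0$. Extend $g$ smoothly to $s<0$. Attach to both manifolds the same connected cap $E=\{-\beta(x)<s<0\}$, where $\beta\ge0$ is a small bump function supported in $\Gamma$. We obtain a smooth Riemannian manifold $M_e$, and a $C^{1,\alpha}$ manifold $M_e'$ with a $C^{0,\alpha}$ metric.

Let $G$ and $G'$ be their Dirichlet Green functions. They are positive, tend to zero at the boundary, and are comparable to $d^{2-n}$ near the diagonal in the interior \cite{GW}. Take a Dirichlet solution on $M_e$ with source in $E$, and replace it on $M$ by the $g'$-harmonic function with the same trace. Equality of the DN maps shows that the result is the solution on $M_e'$. Hence $G=G'$ on $E\times E$.

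A \emph{matching} is a $C^{1,\alpha}$ isometric embedding $\Psi$ of a connected open set $W\subset M_e^\circ$ into $(M_e')^\circ$ such that $G'(\Psi x,\Psi y)=G(x,y)$ for $x\ne y$. The identity on $E$ is a matching.

Two matchings $(W,\Psi)$ and $(W_1,\Psi_1)$ that agree on a nonempty open set combine to a matching on $W\cup W_1$. Indeed, fix $y\in W_1$. The functions $G'(\Psi x,\Psi_1y)$ and $G(x,y)$ of $x\in W$ are $g$-harmonic away from at most two points, and agree on an open set. So they agree everywhere. Comparing their poles shows that $\Psi x=\Psi_1y$ exactly when $x=y$.

\subsection{Enlarging a matched ball}

\begin{proposition}\label{prop:grow}
Let $\mathcal C\subset M_e^\circ$ and $\mathcal C'\subset(M_e')^\circ$ be compact. There is $\sigma_0>0$ such that every matching on a ball $B(p,\sigma)$, with $\sigma\le\sigma_0$, $p\in\mathcal C$ and $\Psi p\in\mathcal C'$, extends to a matching on $B(p,1.01\sigma)$.
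\end{proposition}

\begin{proof}
\emph{Harmonic coordinates.} Dilate charts at $p$ and $\Psi p$ by the factor $1/(0.99\sigma)$. After linear normalizations, as $\sigma\to0$ the metrics converge locally to the Euclidean metric, in $C^\infty$ and in $C^{0,\alpha}$ respectively, and $\Psi$ converges to the identity. By the Green function bounds, Liouville's theorem and Schauder estimates, the rescaled $G$ and $G'$ converge to the Newtonian kernel. The convergence includes derivatives with respect to the pole in the matched ball. It is smooth for $G$, with scale invariant bounds near the pole, and in $C^{1,\alpha}$ for $G'$.

Let $U_0$ and $U_j$ be the multiples of $G(\cdot,p)$ and $\p_{p_j}G(\cdot,p)$ that converge to $|\xi|^{2-n}$ and $\xi^j|\xi|^{-n}$. Define $U_0'$ and $U_j'$ in the same way from $G'(\cdot,\Psi p)$. The maps
\[
X=(U_1,\dots,U_n)/U_0,\qquad X'=(U_1',\dots,U_n')/U_0'
\]
converge to the inversion $\xi/|\xi|^2$, and $X'\circ\Psi=X$ on the matched ball. For small $\sigma$, they are charts from punctured neighborhoods of $p$ and $\Psi p$ onto $\{|x|>1/20\}$. In these charts the matched ball contains $\{|x|\ge1\}$.

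With $A_g=(\det g)^{1/2}g^{-1}$, let $D$ and $A$ be the conductivities
\[
D=X_*(U_0^2A_g),\qquad A=X'_*(U_0'^2A_{g'}).
\]
Both converge to $I$, and they agree for $|x|\ge1$. A function $U$ is $g$-harmonic exactly when $U/U_0$ solves the equation for $D$, and similarly for $A$. In particular, the coordinate functions are solutions, so $\diver D=\diver A=0$. The equations can thus be written in nondivergence form, and their solutions are $C^{2,\alpha}$. Modify $D$ and $H=A-D$ inside $B_{1/10}$ by cutoffs, so that $D=I$ and $H=0$ near the origin. Then (H1) and the conditions on $H$ in (H2) hold for small $\sigma$.

Call $u=U/U_0$ a \emph{global solution} if $U$ is harmonic on the part of $M_e$ enclosed by a sphere $\{|X|=R\}$, away from $p$, and vanishes on $\p M_e$. Let $R=4$. Cutting $U$ off inside the matched ball writes it as a Green potential with source in that ball. The potential of the same source on $M_e'$, divided by $U_0'$, gives a global solution for $g'$ that agrees with $u$ on $\{|x|\ge1\}$. The quotients $\p_p^aG(\cdot,p)/U_0$ are global solutions for every $R$. After scaling they converge to a spanning family of harmonic polynomials. Their partners are the corresponding quotients for $G'$.

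\emph{Filling the hole.} Take a cutoff $\chi_1$ that equals $1$ on $B_{0.41}$ and is supported in $B_{1/2}$. Fix one of the two manifolds, and let $\cL^0$ be the differential part of the corresponding $\cL_j$. For $w\in L^2(B_{1/2})$, the commutator $[\cL^0,\chi_1]w$ lies in $H^{-1}$. Let $u_w$ solve the Dirichlet problem with this source on the part of the manifold enclosed by $\{|x|=1/2\}$. Let $Ew$ solve $\diver(D\nabla Ew)=[\cL^0,\chi_1]w$ in $B_{1/2}$, with zero boundary values. If $w$ agrees with a global solution $u$ on the support of $\nabla\chi_1$, then $u_w=\chi_1u$.

We claim that $u_w-Ew\to0$ in $H^1(B_{0.3}\setminus B_{1/6})$ as $\sigma\to0$, uniformly for $\|w\|\le1$. Comparison with $U_0$, or with $U_0'$, and the maximum principle bound $u_w$ inside $\{|x|=0.4\}$. So every limit of $u_w$ has a removable singularity at the origin. It then solves the same Euclidean Dirichlet problem as the limit of $Ew$, which proves the claim.

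Take $\chi=0$ on $B_{1/5}$ and $\chi=1$ outside $B_{1/4}$, and define
\[
\cK_jw=-[\cL^0,\chi](u_w-Ew)-(1-\chi)\cL^0Ew .
\]
The norm of $\cK_j$ on $L^2(B_{1/2})$ tends to zero. For a global solution $u$, the function $\chi u+(1-\chi)Eu$ solves $\cL_j=0$. All solutions arise in this way, since the Dirichlet problem for $\cL_j$ is uniquely solvable. The preceding discussion therefore gives (H2)--(H4).

\emph{Conclusion.} Theorem~\ref{thm:cond} gives $A=D$ on $\{|x|^2>0.85\}$. The functions $1/U_0$ and $1/U_0'$ solve the same smooth equation there, and agree for $|x|\ge1$. So they agree throughout. Hence $\Psi_1=(X')^{-1}\circ X$ pushes $A_g$ forward to $A_{g'}$, and is an isometry because $n\ge3$. It extends $\Psi$ to a set containing $B(p,1.01\sigma)$. Unique continuation in each variable shows that it is a matching.
\end{proof}

\subsection{Proof of the rigidity result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
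The union of all matchings that extend the identity on $E$ is a matching $(W,\Psi)$. Fix $q\in E$. The identity $G'(\Psi p,q)=G(p,q)$ shows that $\Psi p$ approaches the boundary exactly when $p$ does.

Suppose that $W$ has a frontier point in $M_e^\circ$. Take $p\in W$ close to it, and let $B(p,\sigma)$ be the largest ball about $p$ contained in $W$. Proposition~\ref{prop:grow} enlarges this ball, contradicting the maximality of $W$. Hence $W=M_e^\circ$. The image of $\Psi$ is open and closed, so $\Psi$ is an isometry of the interiors. It maps $M^\circ$ onto $(M')^\circ$, and extends to a homeomorphism $M\to M'$ of the metric completions. It fixes the set $\{\beta>0\}\subset\Gamma$.

Let $\phi\in C_c^\infty(\Gamma)$, and let $u_\phi$ and $u_\phi'$ be its two harmonic extensions. The functions $u_\phi$ and $u_\phi'\circ\Psi$ are $g$-harmonic, and have the same Cauchy data on $\{\beta>0\}$. They therefore coincide. Thus $\phi=\phi\circ\Psi$ on $\p M$ for every such $\phi$, and $\Psi|_\Gamma=\Id$.
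\end{proof}

\end{document}
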